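# Modular symbols for GL_d modulo the Eisenstein ideal over a rational function field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$ and $F=\mathbb F_q(t)$. Fukaya, Kato and Sharifi predicted that modular symbols for $\mathrm{GL}_d$, taken modulo an Eisenstein ideal, describe the arithmetic of $\mathrm{GL}_{d-1}$. For $d=2$ they made a precise conjecture, the analogue over $F$ of Sharifi's conjecture.

We prove this conjecture, and a version of it for every $d$.

The main theorem (Theorem 9) concerns the map that sends a modular symbol on the Bruhat-Tits building of $\mathrm{PGL}_d$ to a cup product of $d$ Siegel units on the Drinfeld modular variety of rank $d-1$. This map identifies the Eisenstein quotient of the cuspidal modular symbols, integrally, with a second Galois cohomology group. Its inverse comes from the Galois action on the cohomology in rank $d$. We take a primitive nebentypus and a prime $\ell$ outside an explicit finite set. For $d\ge3$ we assume that the residual representation for $\mathrm{GL}_{d-1}$ is irreducible.

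# Chapter 1. Introduction

## 1.1. Modular symbols and cyclotomic fields

The homology of the modular curve $X_1(N)$ relative to its cusps is generated by Manin symbols $[u:v]$. Busuioc [Bu] and Sharifi [Sh1] found that
$$[u:v]\mapsto\{1-\zeta_N^u,\,1-\zeta_N^v\}$$
defines a map $\varpi$ to $K_2$ of the cyclotomic field. It kills the Eisenstein ideal ([FK], [SV], [Xu]). The Galois action on the cohomology of $X_1(N)$ gives a map $\Upsilon$ in the opposite direction.

Sharifi conjectured that $\varpi$ and $\Upsilon$ are mutually inverse, which refines the Iwasawa main conjecture. Fukaya and Kato [FK] proved $\xi'\Upsilon\varpi=\xi'$, where $\xi'$ is the derivative of a $p$-adic $L$-function. See [Sh2] for a recent account.

## 1.2. Modular symbols in positive characteristic

Over $\mathbb F_q(t)$, modular symbols for $\mathrm{GL}_2$ are due to Teitelbaum [Te]. Kondo and Yasuda [KY1] defined them for $\mathrm{GL}_d$, as classes of apartments in arithmetic quotients of the building, and bounded the exponent of their cokernel in Borel-Moore homology. In [KY2] they computed the regulators of products of Siegel units on Drinfeld modular varieties.

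Fukaya, Kato and Sharifi [FKS, §3] formulated Sharifi's conjecture over $\mathbb F_q(t)$ and outlined a proof of $\xi'\Upsilon\varpi=\xi'$ there. This gives the conjecture when $\xi'$ is a unit. In [FKS, §4] they asked for a similar relation between $\mathrm{GL}_d$ and $\mathrm{GL}_{d-1}$. They did not construct $\Upsilon$ for $d\ge3$, and we know of no earlier isomorphism theorem in that range.

## 1.3. Our result

Let $\mathcal S_d$ be the module of cuspidal modular symbols for $\mathrm{GL}_d$ of level $\Gamma_1(N)$ and primitive character $\theta$, with coefficients in an $\ell$-adic ring of integers $\mathcal O$. Let $\mathfrak m$ be a maximal ideal of the Hecke algebra for $\mathrm{GL}_{d-1}$ whose residual Galois representation is absolutely irreducible. It determines an Eisenstein ideal $I$ for $\mathrm{GL}_d$, and a Galois lattice $B$ in the middle cohomology of the Drinfeld modular variety of rank $d-1$.

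Under condition (2.1) on $\ell$, we show that cup products of Siegel units give an isomorphism
$$\varpi:\ \mathcal S_d/I\mathcal S_d\ \xrightarrow{\ \sim\ }\ H^2(\operatorname{Spec}\mathbb F_q[t],\,j_*B(d)),$$
and we construct its inverse $\Upsilon$. In particular, Siegel symbols generate the right side, and the order of the left side is given by a product of $L$-values.

For $d=2$ the hypothesis on $\mathfrak m$ is empty, and we obtain the conjecture of [FKS, §3]. See Section 6.5, where the normalization of $\Upsilon$ is also discussed.

## 1.4. Outline of proof

**1.4.1.** The variety of rank $d-1$ is a boundary divisor of the variety of rank $d$. Relative cohomology gives an extension $0\to B\to M\to M/B\to0$ of Galois modules. The class $\varpi(\gamma)$ is the image of a zeta element $\zeta(\gamma)$ under the connecting homomorphism.

**1.4.2.** A finite sum $\Theta$ of Hecke operators kills all cusp forms. A computation with Whittaker functions (Chapter 4) shows that $\Theta$ identifies $M/IM$ with $B$, up to constituents that have no cohomology on the affine line. This defines $\Upsilon$.

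**1.4.3.** The Cayley-Hamilton theorem for Frobenius reads $(\mathrm{Fr}-q^d)D(\mathrm{Fr})=-\Theta$, for an explicit polynomial $D$. The regulator formula identifies the image of $D(\mathrm{Fr})$ with zeta elements. Together these give $\varpi\Upsilon=1$, with no factor $\xi'$.

**1.4.4.** It remains to show that $\Upsilon$ is surjective. We realize the Drinfeld modular variety as a degeneracy locus in a projective space over $\mathbb F_q$ and apply a weak Lefschetz theorem (Chapter 5).

## 1.5. Remarks

**1.5.1.** Obtaining $\varpi$ by specializing zeta elements at the boundary is the idea of [FK] and [FKS]. Proposition 8 is a form of the regulator formula of [KY2]; we include a short proof to fix its normalization. For modular curves, cohomology relative to the cusps enters the construction of $\Upsilon$ in [Sh2]. The cycles in Section 5.2 are of the kind studied by Anderson [An] in rank one and by Álvarez [Al] in higher rank. The vanishing argument in Section 5.3 is in the style of [FL].

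**1.5.2.** We do not treat other function fields, imprimitive characters, or reducible residual representations when $d\ge3$.

## 1.6. Dictionary

| | over $\mathbb Q$ | over $\mathbb F_q(t)$ |
|---|---|---|
| modular symbol | geodesic between cusps | apartment of a basis |
| modular variety | $Y_1(N)$ | Drinfeld modular variety of rank $d$ |
| boundary | cusps above $\infty$ | Drinfeld modular variety of rank $d-1$ |
| units on the boundary | $1-\zeta_N^u$ | torsion points $x(u)$ |
| target of $\varpi$ | $K_2(\mathbb Z[\mu_N])^+\otimes\mathbb Z_p$ | $H^2(\operatorname{Spec}\mathbb F_q[t],j_*B(d))$ |

# Chapter 2. Modular symbols

We describe the cuspidal modular symbols by linear algebra over the constant field, and compute a generating series of Hecke operators on them.

## 2.1. Notation

Let $k=\mathbb F_q$, of characteristic $p$. Put $A=k[t]$, $F=k(t)$, $F_\infty=k((1/t))\supset O_\infty$, and $|a|=q^{\deg a}$. Fix $d\ge2$ and a monic $N\in A$ of degree $m\ge1$. Put $V=A/N$ and $G=V^\times/k^\times$. Fix a character $\theta$ of $G$ that is primitive modulo $N$, and a prime $\ell$ with
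$$\ell\nmid q\cdot|V^\times|\cdot\prod_{i=1}^d(q^i-1).\tag{2.1}$$

Let $K/\mathbb Q_\ell$ be a finite extension containing $\mu_p$ and the values of $\theta$. We take it so large that the finitely many eigensystems and Galois representations below are defined over it. Let $\mathcal O$ be its ring of integers and $\kappa$ its residue field. The letter $R$ denotes $\mathcal O$ or a quotient of it, and $r$ denotes $d-1$ or $d$. We write ${}^\vee$ for the $\mathcal O$-dual.

## 2.2. Harmonic cochains

**2.2.1.** A *triple* $(\Lambda,\lambda,c)$ of rank $r$ consists of a free $A$-module $\Lambda$ of rank $r$, an $A$-linear surjection $\lambda:\Lambda\to V$, and an oriented chamber $c$ of the building of $\Lambda\otimes F_\infty$.

We present $c$ by an ordered basis $z_1,\dots,z_r$ of $\Lambda\otimes F_\infty$. Put $h(\sum a_jz_j)=\max_j(r\deg a_j+j)$. The vertices of $c$ are the lattices $\{h\le1\},\dots,\{h\le r\}$. For $v\ne0$ write $h(v)=r\nu(v)+j(v)$ with $1\le j(v)\le r$.

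**2.2.2.** Let $\widetilde{\mathcal M}_r(R)$ be the module of $R$-valued functions on isomorphism classes of triples that are Borel-Moore cycles (harmonic cochains) in the variable $c$. For $r\ge2$ this is $H^{\mathrm{BM}}_{r-1}(\Gamma_1(N)\backslash\mathcal{BT}_\bullet,R)$ in the notation of [KY1], because stabilizers have order prime to $\ell$.

An element $a\in G$ acts by replacing $\lambda$ with $a^{-1}\lambda$. Let $\mathcal M_r(R)$ be the $\theta$-part. Let $\mathcal S_r(R)\subset\mathcal M_r(R)$ consist of the cuspidal elements, those whose constant terms along all proper parabolic subgroups vanish (see Section 4.1 for the adelic description). We omit $R$ when $R=\mathcal O$.

**2.2.3.** For monic $n$, the operator $T_n$ sums over all $(\Lambda_1,\lambda_1)$ such that $\Lambda\subset\Lambda_1$ has index (Fitting ideal) $n$ and $\lambda_1$ extends $\lambda$. Its transpose $T_n^t$ sums over the sublattices of index $n$ that surject onto $V$. Let $\mathbb T$ be the polynomial ring over $\mathcal O$ on the symbols $T_n$, with $T_1=1$.

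Put $\Lambda^\circ=\ker\lambda$ and choose $v_1\in\Lambda$ with $\lambda(v_1)=1$. The dual lattice $(\Lambda^\circ)^*$ surjects onto $V$ by $y\mapsto y(Nv_1)$. This *duality* on triples preserves cuspidality, exchanges $T_n$ with $T_n^t$, and exchanges $\theta$ with $\theta^{-1}$.

## 2.3. Manin symbols

Let $r=d$. For nonzero $v_1,\dots,v_d$, let $\langle v,c\rangle$ be the sign of the permutation $(j(v_1),\dots,j(v_d))$, or $0$ if this is not a permutation. When $v$ is a basis, this function of $c$ is the fundamental class of its apartment. For $u\in V^d$, define the *Manin symbol*
$$[u_1:\dots:u_d](\Lambda,\lambda,c)=\sum_v\langle v,c\rangle,$$
where $v$ runs over the $A$-bases of $\Lambda$ with $\lambda(v_i)=u_i$.

The set $h(\Lambda\setminus0)$ is stable under adding $d$, and it has a least element $h_i$ in each class $i$ modulo $d$. Vectors $v_i\in\Lambda$ with distinct $j(v_i)$ span a sublattice whose index has degree $(\sum h(v_i)-\sum h_i)/d$. So the sum above is finite.

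Call a triple *stable* if the $h_i$ are $d$ consecutive integers. Then $\Lambda=A\otimes_k\Lambda_0$ with $\Lambda_0=\{v\in\Lambda:h(v)\le\max h_i\}$, and $c$ corresponds to a complete flag in $\Lambda_0$.

**Lemma 1.** *An element of $\widetilde{\mathcal M}_d(R)$ is determined by its values on stable triples. The module $\widetilde{\mathcal M}_d$ is free of finite rank, and $\widetilde{\mathcal M}_d(R)=\widetilde{\mathcal M}_d\otimes R$. The same holds in rank $d-1$.*

*Proof.* If a triple is not stable, some $a\in h(\Lambda\setminus0)$ has $a+1\notin h(\Lambda\setminus0)$. Let $h_i\equiv a$ and $h_j\equiv a+1$, so that $h_j\ge h_i+d+1$. Consider the face of $c$ that omits the vertex $\{h\le a\}$. For each of the other $q$ chambers on this face, the pair $h_i,h_j$ is replaced by $h_i+1,h_j-1$. Harmonicity and induction on $\sum h_i^2$ give the first claim.

The stable values form a family of elements of $\mathrm{St}(\Lambda_0)\otimes R$, where $\mathrm{St}(\Lambda_0)$ is the top homology of the Tits building of $\Lambda_0$. There is one element for each isomorphism class of $\lambda|_{\Lambda_0}$, and it is invariant under the automorphism group of that map.

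The stable values of $[u]$ are the sums of the apartments of the bases of $\Lambda_0$ that lift $u$. Apartments generate $\mathrm{St}(\Lambda_0)$, and $\ell\nmid|\mathrm{GL}_d(k)|$. Hence every such family occurs. ∎

## 2.4. The Orlik-Solomon algebra

Let $\mathcal A$ be the exterior algebra over $\mathcal O$ on symbols $e_u$, for $u\in V\setminus0$, modulo the relations
$$e_{au}=e_u\quad(a\in k^\times),\qquad e_ue_{u'}=e_{u+u'}e_{u'}+e_ue_{u+u'}\quad(u,u'\ k\text{-independent}).$$
This is the Orlik-Solomon algebra [OT] of the arrangement of all rational hyperplanes in $V^*$. The arrangement is supersolvable, so quadratic relations suffice. We have $\mathcal A^i=\bigoplus\mathrm{St}(V')$, where $V'$ runs over the $i$-dimensional $k$-subspaces of $V$.

The derivation $\partial$ with $\partial e_u=1$ is split exact. Its kernel $\mathcal A_0$ is the subalgebra generated by the $e_u-e_1$. Apartments satisfy the displayed relations [AR], so there is a map
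$$\mu:\mathcal A^d\to\widetilde{\mathcal M}_d,\qquad e_{u_1}\cdots e_{u_d}\mapsto[u_1:\dots:u_d].$$

Suppose that the entries of a tuple all lie in $vV$, for a prime $v\mid N$. Then the tuple is fixed by the units congruent to $1$ modulo $N/v$, and $\theta$ is nontrivial on these units. Thus only tuples that generate the $A$-module $V$ contribute to $\theta$-parts.

**Lemma 2.** *The map $\mu$ is injective on $\mathcal A^d_\theta\otimes R$, and $\mathcal S_d(R)\subset\mu(\mathcal A^d_{0,\theta}\otimes R)$.*

*Proof.* If $\lambda$ maps $\Lambda_0$ isomorphically onto $V'$, the stable values of $\mu(\gamma)$ there are the $V'$-component of $\gamma$. They vanish if $\lambda|_{\Lambda_0}$ is not injective. This proves injectivity.

Let $f$ be cuspidal. Let $U$ be the unipotent radical of the stabilizer of a line or hyperplane defined in $\Lambda_0$. Then $U(F_\infty)=U(A)U(t^{-1}O_\infty)$, and the second factor fixes every chamber at the vertex $O_\infty\Lambda_0$. So the constant term at such a chamber is the average of $f$ over the $U(A)$-orbit of $\lambda$.

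Take first a line in $\Lambda_0\cap\ker\lambda$. The orbit is a point, so $f$ vanishes at the stable triples where $\lambda|_{\Lambda_0}$ is not injective. By Lemma 1, $f=\mu(\gamma)$ for some $\gamma$.

Now let $V''\subset V$ have dimension $d-1$ and generate $V$, and fix a complete flag in it. Take $\Lambda_0=V''\oplus kz$ and the hyperplane $V''$. In the orbit, $\lambda(z)$ runs over all of $V$. The vanishing of the average says that the values of $\gamma$ on the flags extending the given one, summed over all $V'\supset V''$, add up to zero. This means $\partial\gamma=0$. ∎

From now on we regard $\mathcal S_d$ as a submodule of $\mathcal A^d_{0,\theta}$.

## 2.5. A generating series

Put $\mathcal L(s)=\sum_nT_n^ts^{\deg n}$. Fix a triple and set
$$E_j(u)=\sum_{\lambda(v)=u,\ j(v)=j}s^{\nu(v)},\qquad \widetilde E_j(u)=E_j(u)-E_j(1)\qquad(u\neq0).$$
Translation by a fixed vector preserves $h(v)$ when $h(v)$ is large. Hence $\widetilde E_j(u)$ is a Laurent polynomial, and $\sum_j\widetilde E_j(u)$ vanishes at $s=1$.

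Write $\gamma\in\mathcal A^d_{0,\theta}$ as the image of an element $\sum c_u\prod_i(e_{u_i}-e_1)$ of the $\theta$-part of the exterior algebra.

**Lemma 3.** *There is an integer $b$, depending only on the triple and the basis $z$, such that*
$$(\mathcal L(s)\mu(\gamma))(\Lambda,\lambda,c)=s^{b}\sum_uc_u\det\big(\widetilde E_j(u_i)\big)_{i,j}.$$
*In particular $\mathcal L(s)\mu(\gamma)$ is a polynomial.*

*Proof.* Expanding the determinant gives $\det(E_j(u_i))=\sum_{\lambda(v_i)=u_i}\langle v,c\rangle s^{\sum\nu(v_i)}$. Group the terms by the sublattice that the $v_i$ span. If the $u_i$ generate $V$, the result is $s^{-b}(\mathcal L(s)[u])(\Lambda,\lambda,c)$. Now use multilinearity. The last claim follows because there are finitely many stable triples. ∎

# Chapter 3. Drinfeld modular varieties and the main theorem

We introduce the varieties, state the known results that we use, and formulate the theorem. Cohomology is étale, with coefficients in $\mathcal O$ unless indicated, and is replaced by its $\theta$-part whenever $G$ acts.

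A bar over a $k$-scheme denotes base change to $\bar k$. We write $\sigma$ for the geometric Frobenius of $k$, and $\sigma_\infty\in G_F$ for a geometric Frobenius element at $\infty$. The letter $j$ now denotes the inclusion of the generic point.

We assume $m>d$. Otherwise $\mathcal S_d=0$ by Lemma 2, and the group $\mathcal Y$ below is zero as well, because the polynomials $\chi_\pi$ of Section 3.3 are trivial.

## 3.1. The varieties

Let $\mathbb P$ be the projective space over $k$ of nonzero $k$-linear maps $x:V\to\mathbb G_a$. Put $(\tau x)(u)=x(u)^q$ and $(tx)(u)=x(tu)$. Let $L_i\subset\mathbb P$ be the locus where $x,\tau x,\dots,\tau^ix$ are dependent. It is the union of the rational subspaces $\mathbb P(W)$ with $\dim W\le i$. Thus $\Omega=\mathbb P\setminus L_{m-1}$ is the complement of the rational hyperplanes. On $\Omega$ we normalize $x(1)=1$.

For $x\in\Omega$ there is a unique $\phi=\sum_{i<m}g_i\tau^i$ with $\phi x=tx$. Let $X_r\subset\Omega$ be the closed subscheme where $g_i=0$ for all $i>r$, and put $Y_r=X_r\setminus X_{r-1}$. These are affine schemes, and we view them over $\operatorname{Spec}A$ through $g_0$.

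Over $\operatorname{Spec}A[1/N]$, the scheme $Y_r$ classifies Drinfeld modules of rank $r$ with a point of order $N$. Since $N$-torsion is étale there, $X_r$ is smooth of relative dimension $r-1$ and $X_{r-1}$ is a smooth divisor in it. We write $S$ for a sufficiently small dense open subset of $\operatorname{Spec}A[1/N]$.

The functions $x(u)/x(1)$ are the Siegel units. Sending $e_u-e_1$ to the Kummer class of $x(u)/x(1)$ identifies $\mathcal A_0^i$ with $H^i(\bar\Omega,\mathcal O(i))$. Since $\ell\nmid q-1$, we obtain
$$\zeta:\ \mathcal S_d\subset\mathcal A^d_{0,\theta}\cong H^d(\Omega,\mathcal O(d)).$$

## 3.2. Hecke operators at the boundary

On $Y_{r,F}$, the correspondence $T_n$ sends $(\phi,x)$ to the sum of the quotients $(\phi/J,x)$. Here $J$ runs over the finite submodules with Fitting ideal $n$ and $J\cap x(V)=0$. It acts on cohomology by pullback. Define a ring automorphism
$$\mathrm{Eis}:\mathbb T\to\mathbb T,\qquad T_n\mapsto\sum_{ab=n}|a|^{d-1}T_b .$$

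**Lemma 4.** *The correspondence $T_n$ extends to a finite correspondence on $X_{d,F}$ that carries $X_{d-1,F}$ into itself. Its restriction to $Y_{d-1,F}$ is $\mathrm{Eis}(T_n)$.*

*Proof.* Take a point of $X_d$ over a valuation ring that contains $F$ and has algebraically closed fraction field, with generic point in $Y_d$. Nonzero torsion points have absolute value at least $1$. The integral ones reduce isomorphically onto the torsion of the reduction.

Hence $P(z)=z\prod_{y\in J\setminus0}(1-z/y)$ is integral, and its reduction is the isogeny whose kernel is the integral part $J_0$ of $J$. It follows that $(P\phi P^{-1},Px)$ is an integral point of $X_d$ whose reduction has the same rank. As $X_d$ is affine, the second projection extends to the normalization of $X_{d,F}$ in the Hecke covering.

Suppose that the reduction has rank $d-1$. The torsion is then an extension of $F/A$ by $(F/A)^{d-1}$. Given $J_0$ with Fitting ideal $b$, the number of $J$ with $J/J_0\cong A/a$ is $|a|^{d-1}$. ∎

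## 3.3. Galois representations

**Theorem 5** (known results).

1. ([Laf, VI.9, VII.5]) *A cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n$ that is Steinberg at $\infty$ has an absolutely irreducible $n$-dimensional Galois representation $V_\pi$. It is pure of weight $n-1$ and is compatible with the local Langlands correspondence at every place. In particular, $\sigma_\infty$ has eigenvalues $1,q,\dots,q^{n-1}$, and the inertia invariants at $\infty$ are the eigenline for $1$.*
2. ([JPSS], [Sha]) *The space $\mathcal S_r\otimes K$ is a direct sum of lines of newforms of conductor $N$, belonging to distinct $\pi$. We write $\pi$ also for the eigensystem. If $L_A$ denotes the Euler product over the finite places, then*
$$\sum\pi(T_n)s^{\deg n}=L_A(V_\pi,s),\qquad\sum\pi(T_n^t)s^{\deg n}=L_A(V_\pi^*(1-r),s).$$
3. ([Dr], [Lau, Ch. 12], with [SS] for the concentration in the middle degree) *For $\pi$ as in (2), the generalized $\pi$-eigenspace of $H^{r-1}(Y_{r,\bar F},K)$ is $V_\pi$.*

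For $\pi$ as in (2), the conductors of $V_\pi$ and of its determinant agree at every finite place. So inertia at such a place acts as the sum of a character and a trivial representation. The character has order prime to $\ell$.

Let $\chi_\pi(s)$ be the characteristic polynomial of $\sigma$ on $H^1(\bar{\mathbb P}^1,j_*V_\pi)$. It has degree $m-r-1$ by the Euler characteristic formula. Its roots are $\ell$-adic units, and they have absolute value $q^{r/2}$ by Deligne's theorem. On $H^1(\bar{\mathbb A}^1,j_*V_\pi)$ the characteristic polynomial is $(s-q^r)\chi_\pi(s)$.

Put $e=m-d-1$ and
$$\Theta_i=\sum_{\deg n\le i}T_n,\qquad\Theta=\Theta_{e+1},\qquad D(s)=\sum_{i=0}^e\Theta_is^{e-i},$$
$$\Delta(s)=(s-q^d)D(s)+\Theta,\qquad\eta=\Delta(0).$$

**Lemma 6.** *Let $\Pi$ be an eigensystem in $\mathcal S_d$, and let $\pi$ be one in $\mathcal S_{d-1}$.*

1. *We have $\Pi(\Theta)=0$, $\Pi(D)=\chi_\Pi$, and $\Pi(\mathcal L(s))=\Pi(\Delta(q^ds))/\Pi(\eta)$.*
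2. *The homomorphism $\pi\circ\mathrm{Eis}$ sends $\Delta$ to $\chi_\pi$, and sends $\Theta$ to $\chi_\pi(q^d)\ne0$.*
3. *Both $\Pi$ and $\pi\circ\mathrm{Eis}$ kill $\Theta_i-q^d\Theta_{i-1}$ for $i>e+1$.*

*Proof.* We have $\Delta(s)=\sum_{i\le e+1}(\Theta_i-q^d\Theta_{i-1})s^{e+1-i}$ and
$$\sum_{i\ge0}(\Theta_i-q^d\Theta_{i-1})s^i=\frac{1-q^ds}{1-s}\sum_nT_ns^{\deg n}.$$
Let $\chi^*$ denote the reversal of a polynomial $\chi$. The trace formula gives $L_A(V_\pi,s)=(1-s)\chi^*_\pi(s)$, and likewise for $\Pi$. The map $\mathrm{Eis}$ multiplies $\sum T_ns^{\deg n}$ by $(1-q^ds)^{-1}$. So the right side becomes $(1-q^ds)\chi_\Pi^*(s)$ under $\Pi$, and $\chi_\pi^*(s)$ under $\pi\circ\mathrm{Eis}$. Both have degree $e+1$. The formula for $\mathcal L$ follows from Poincaré duality. ∎

## 3.4. The place at infinity

**3.4.1.** For a $G_F$-module $Z$ of finite type over $\mathcal O$, let $Z^0$ be the direct summand on which $\sigma_\infty-1$ is topologically nilpotent. This is an exact functor.

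**Proposition 7.** *There is an isomorphism of $\mathbb T$-modules $H_c^{r-1}(Y_{r,\bar F})^0\cong\mathcal M_r^\vee$. This module maps onto $H^{r-1}(X_{r,\bar F})^0$, and restriction gives $H^{r-1}(X_{r,\bar F})^0\cong H^{r-1}(Y_{r,\bar F})^0$.*

*Proof.* The case $r=1$ is clear. For $r\ge2$, work with finite coefficients $R$ and pass to the limit. Analytically, $Y_r$ is the quotient of Drinfeld's symmetric space by the free action of $\Gamma=\Gamma_1(N)$.

By [SS], Galois acts on $H^b$ of the symmetric space through the Tate twist $(-b)$, and $H^{r-1}$ is the module of harmonic cochains. The numbers $1,q,\dots,q^{r-1}$ are distinct modulo $\ell$, so the Hochschild-Serre spectral sequence splits under $\sigma_\infty$. The part for the eigenvalue $1$ is $H^*(\Gamma\backslash\mathcal{BT}_\bullet,R)$. The part of $H^{r-1}$ for the eigenvalue $q^{r-1}$ is the module of $\Gamma$-invariant harmonic cochains. Poincaré duality and the duality of 2.2.3 give the first claim.

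The reduction map from $Y_r$ to $\Gamma\backslash\mathcal{BT}_\bullet$ is proper. On this quotient the map $H_c^{r-1}\to H^{r-1}$ is surjective, since it is dual to the inclusion of finitely supported top cycles among all top cycles. So $H_c^{r-1}(Y_{r,\bar F})^0$ maps onto $H^{r-1}(Y_{r,\bar F})^0$.

Finally, by the Gysin sequence and induction, the eigenvalues on $H^*(X_{r-1,\bar F},\kappa)(-1)$ lie in $\{q,\dots,q^{r-1}\}$. Hence $X_r$ and $Y_r$ have the same $0$-parts. ∎

**3.4.2.** Above the interior of a chamber $c$ lies the polyannulus $|z_1|<\dots<|z_d|<|tz_1|$. Its $H^{d-1}$ is generated by the symbol $\{z_2/z_1,\dots,z_d/z_1\}$. Taking the coefficient of this symbol gives the residue map ([SS], compare [dS])
$$\mathrm{res}:H^{d-1}(Y_{d,\bar F})(d-1)\to\mathcal M_d .$$
It commutes with $\mathbb T$ and is invariant under the decomposition group at $\infty$.

Since $H^1(I_\infty,\mathcal M_d(1))=\mathcal M_d$, it induces a $\sigma$-invariant map on $H^1(\bar S,H^{d-1}(Y_{d,\bar F})(d))$, and hence on $H^d(\bar Y_{d,S},\mathcal O(d))$. We call these maps $\mathrm{res}$ as well. All signs $\pm$ below depend only on $d$ and on conventions.

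**Proposition 8** (compare [KY2]). *For $\gamma\in\mathcal S_d$ we have*
$$\mathrm{res}\,\zeta(\gamma)=\pm\mathcal L'(1)\gamma=\pm q^d\eta^{-1}D(q^d)\gamma .$$

*Proof.* The Drinfeld module has period lattice $\Lambda^\circ$. The product formula for its exponential gives
$$\frac{x(u)}{x(1)}=\lim_{a\to\infty}\ \prod_{\lambda(v)=u,\ h(v)\le a}v\ \Big/\prod_{\lambda(v)=1,\ h(v)\le a}v .$$
On the polyannulus, $v$ is the product of $t^{\nu(v)}z_{j(v)}$, a constant in $k^\times$, and a $1$-unit. So $x(u)/x(1)$ has the Kummer class of a monomial. The exponent of $z_j$ in it is $\widetilde E_j(u)|_{s=1}$, and the exponent of $t$ is $\frac d{ds}\sum_j\widetilde E_j(u)|_{s=1}$.

The residue of a symbol of $d$ such monomials is, up to sign, the determinant of their exponents of $t,z_2,\dots,z_d$. In $\det(\widetilde E_j(u_i))$, replace the first column by the sum of all columns, which vanishes at $s=1$. This shows that the residue is the derivative of that determinant at $s=1$. Now apply Lemma 3 and Lemma 6(1). ∎

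## 3.5. Statement of Main Theorem

Let $\mathfrak h$ be the image of $\mathbb T$ in $\operatorname{End}(\mathcal S_{d-1})$. Let $\mathfrak m\subset\mathfrak h$ be a maximal ideal whose residual Galois representation $\bar\rho$ is absolutely irreducible. Define the *Eisenstein ideal*
$$I=\ker\big(\mathbb T\xrightarrow{\mathrm{Eis}}\mathbb T\to\mathfrak h_{\mathfrak m}\big),$$
and let $\mathfrak n\supset I$ be the preimage of $\mathfrak m$.

Let $B$ be the image of $H^{d-2}(Y_{d-1,\bar F})$ in $\bigoplus_{\pi\mid\mathfrak m}V_\pi$, where the sum is over the eigensystems belonging to $\mathfrak m$. We let $\mathbb T$ act on $B$ through $\mathrm{Eis}$. Put
$$\mathcal Y=H^2(\operatorname{Spec}A,\,j_*B(d)).$$
It injects into $H^2(S,B(d))$, because $B^{I_v}(d-1)$ has no Frobenius invariants by purity.

Restriction to the affine variety $Y_{d-1}$, followed by the Leray edge map, defines
$$\varpi:\ \mathcal S_d\xrightarrow{\ \zeta\ }H^d(\Omega,\mathcal O(d))\to H^d(Y_{d-1,S},\mathcal O(d))\to H^2(S,B(d)).$$
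Thus $\varpi$ sends $\sum c_u[u_1:\dots:u_d]$, with all $u_i\neq0$, to $\sum c_u\{x(u_1),\dots,x(u_d)\}$.

**Theorem 9.** *Assume (2.1), that $\theta$ is primitive, and that $\bar\rho$ is absolutely irreducible.*

1. *The map $\varpi$ has image $\mathcal Y$ and kernel $I\mathcal S_d$.*
2. *The inverse of $\varpi:\mathcal S_d/I\mathcal S_d\to\mathcal Y$ is the map $\Upsilon$ of Section 6.3.*
3. *Both groups have the same order as $\mathcal O/\prod_{\pi\mid\mathfrak m}\xi_\pi$, where $\xi_\pi=\chi_\pi(q^d)/\chi_\pi(0)$.*

In the usual complex variable, $\xi_\pi$ is the value at $1-d$ of the complete $L$-function of $V_\pi^*$. The proof occupies Chapters 4 to 6.

# Chapter 4. Whittaker coefficients

We abbreviate $\mathcal M_{\mathfrak n}=(\mathcal M_d)_{\mathfrak n}$ and $\mathcal S_{\mathfrak n}=(\mathcal S_d)_{\mathfrak n}$. This chapter proves the following.

**Proposition 10.**

1. *The space $\mathcal M_{\mathfrak n}\otimes K$ is a sum of eigenlines. Each is cuspidal or has eigensystem $\pi\circ\mathrm{Eis}$ with $\pi\mid\mathfrak m$. In particular $\mathcal S_{\mathfrak n}$ is the kernel of $\Theta$.*
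2. *The $\mathbb T$-module $\mathcal M_{\mathfrak n}^\vee$ is cyclic.*
3. *We have $\mathcal M_{\mathfrak n}^\vee/\Theta\mathcal M_{\mathfrak n}^\vee=\mathcal S_{\mathfrak n}^\vee$.*

Throughout the chapter we apply the duality of 2.2.3 without changing notation. Thus $T_n$ sums over sublattices, and the character is $\theta^{-1}$. Lemmas 2 and 3 hold for that character too.

## 4.1. The first coefficient

Let $U\subset\mathrm{GL}_r$ be the upper unipotent subgroup, and put $\mathrm{St}=H_c^{r-1}(\mathcal{BT}_\bullet,\mathcal O)$. By [BS], $\mathrm{St}\cong C_c^\infty(U(F_\infty),\mathcal O)$, with $U$ acting by translation and the diagonal torus by conjugation. Its Jacquet module for a parabolic subgroup $Q$ is the Steinberg module of the Levi, twisted by the modulus character $\delta_Q$.

For $g\in\mathrm{GL}_r(\mathbb A)$, put $\Lambda_g=F^r\cap g^\infty\widehat A^r$ and $\lambda_g(g^\infty y)=y_r\bmod N$. A harmonic cochain $f$ and a vector $w\in\mathrm{St}$ give an automorphic function
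$$f_w(g)=f(\Lambda_g,\lambda_g,g_\infty w).$$
It is invariant under the group $K_1(N)\subset\mathrm{GL}_r(\widehat A)$ of matrices with last row congruent to $(0,\dots,0,1)$.

Fix a character $\psi$ of $F\backslash\mathbb A$ that is unramified at all finite places. The Whittaker coefficient of $f_w$ at $g$ has the form $\omega(g_\infty w)W_f(g^\infty)$, where $\omega(w)=\int w(u)\psi(u)\,du$. Put $a(f)=W_f(1)$. These integrals make sense over $R$, because unipotent groups are locally pro-$p$. Summing over Hermite normal forms gives, for $r\ge2$,
$$a(T_nf)=|n|^{r-1}W_f(\operatorname{diag}(n,1,\dots,1)).\tag{4.1}$$

**Lemma 11.** *A $\mathbb T$-submodule of $\mathcal S_r(R)$ on which $a$ vanishes is zero.*

*Proof.* This is clear for $r=1$. For $r\geq2$ we use Shintani's recursion [Shi]. Let $T_{v,i}$ sum over the sublattices with quotient $(A/v)^i$ that surject onto $V$. By Möbius inversion, it is a polynomial in the $T_{v^a}$ with coefficients in $\mathbb Z[1/p]$.

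Let $\epsilon$ be a partition with at most $r$ parts, and at most $r-1$ parts if $v\mid N$. Then $W_{T_{v,i}f}(v^\epsilon)$ is a sum of the values $W_f(v^{\epsilon+\epsilon'})$, each multiplied by a power of $q$. Here $\epsilon'\in\{0,1\}^r$ has sum $i$, and $\epsilon'_r=0$ if $v\mid N$. Nondominant terms vanish. The highest term in the dominance order has $\epsilon'=(1,\dots,1,0,\dots,0)$.

By induction on size and dominance, at all $v$ together, $W_f$ vanishes on the mirabolic subgroup of $\mathrm{GL}_r(\mathbb A^\infty)$ for every $f$ in the submodule. The Fourier expansion of cusp forms [Sha] then gives $f_w(1)=0$ for all $w$. All pairs $(\Lambda,\lambda)$ are isomorphic, so $f=0$. ∎

## 4.2. Constant terms

Let $Q_0$ be the stabilizer of the hyperplane spanned by the last $d-1$ basis vectors. Take the constant term of $f$ along $Q_0$, restrict it to $\mathrm{GL}_{d-1}$, and divide by the modulus character. The result is a harmonic cochain $\mathrm{ct}(f)$ of rank $d-1$.

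**Lemma 12.** *Let $f\in\mathcal M_{\mathfrak n}\otimes R$. Then $\mathrm{ct}(f)\in\mathcal S_{d-1,\mathfrak m}\otimes R$ and $\mathrm{ct}(Tf)=\mathrm{Eis}(T)\,\mathrm{ct}(f)$. If $\mathrm{ct}(f)=0$, then $f$ is cuspidal.*

*Proof.* We determine all constant terms for $R=\mathcal O$. The general case follows by reduction.

Suppose that a proper parabolic $Q$, of type $(d_1,d_2,\dots)$, is minimal among those with nonzero constant term. That constant term is $\delta_Q$ times a sum of cusp forms in representations $\pi_1\otimes\pi_2\otimes\cdots$ that are Steinberg at $\infty$. The corresponding Hecke eigenvalues are those of $V_{\pi_1}\oplus V_{\pi_2}(-d_1)\oplus\cdots$. By Chebotarev's theorem, the semisimplified reduction of this sum is $\bar\rho\oplus\kappa(1-d)$.

So there are two blocks. The first contains the eigenvalue $1$ of $\sigma_\infty$, and therefore reduces to $\bar\rho$. Thus $Q$ has type $(d-1,1)$. The character $\pi_2$ factors through $G$ and has trivial reduction, so it is trivial. The central character of $\pi_1$ is then primitive modulo $N$.

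Let $\Lambda_1\subset\Lambda$ be a saturated sublattice of corank one. If $\lambda(\Lambda_1)\subset vV$ for some $v\mid N$, the constant term along its stabilizer is invariant under the scalars in $\mathrm{GL}(\Lambda_1\otimes\widehat A)$ congruent to $1$ modulo $N/v$. It therefore vanishes. The remaining case $\lambda(\Lambda_1)=V$ is recorded by $\mathrm{ct}(f)$.

Finally, count sublattices that meet $\Lambda_1$ in a given sublattice of index $b$ and have index $a$ in $\Lambda/\Lambda_1$. There are $|b|$ of them, and the modulus character contributes $|a|^{d-1}/|b|$. This gives the formula for $\mathrm{ct}(T_nf)$. ∎

**Lemma 13.** *Let $f\in\mathcal M_{\mathfrak n}\otimes R$. If $\sum_{\deg n=i}a(T_nf)=0$ for all large $i$, then $a(\mathrm{ct}(f))=0$.*

*Proof.* Let $U'\subset U$ be defined by $u_{12}=0$. Let $U''$ be generated by the upper unipotent group on the indices $2,\dots,d$ and the root groups of $E_{21},\dots,E_{d-1,1}$. Give both groups the character $\psi(u_{23}+\dots+u_{d-1,d})$, and let $f_w'$ and $f_w''$ be the corresponding Fourier coefficients.

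Exchange the root $E_{1,i+1}$ for $E_{i1}$, for $i=2,\dots,d-1$ in turn. The root exchange lemma [GRS, Lemma 7.1], which is Fourier inversion on $F\backslash\mathbb A$, gives
$$f''_w(g)=\int_{\mathbb A^{d-2}}f'_w(n(x)g)\,dx,\qquad n(x)=1+\sum_{i=2}^{d-1}x_iE_{i1}.$$

Write $[y]=\operatorname{diag}(y,1,\dots,1)$ for $y\in F_\infty^\times$, and consider $f'_w([y]n(x))$. Use right invariance under $1+zE_{1,i+1}$, for $i=d-1,\dots,2$ in turn. This shows that the function vanishes unless the finite part of $x$ is integral and $x_\infty$ lies in a box independent of $y$. For integral $x$, the finite part of $n(x)$ lies in $K_1(N)$. Hence
$$f''_w([y])=|y|^{2-d}f'_{w_1}([y]),\tag{4.2}$$
where $w_1$ is a power of $q$ times the integral of $n(x_\infty)w$ over the box. Take $w$ invariant under $[O_\infty^\times]$. Then $w_1$ is invariant too.

Expand the right side of (4.2) in the coordinate $u_{12}$. The constant coefficient of $f'_{w_1}([y])$ is proportional to $|y|^{d-1}$, by the description of the Jacquet module. Also $\omega([y]w_1)=|y|^{d-1}\beta(y)$, where $\beta$ is locally constant on $F_\infty$ and depends only on $|y|$. By (4.1), the other coefficients add up to
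$$(q-1)|y|^{d-1}\sum_i\beta(t^iy)\sum_{\deg n=i}a(T_nf).$$
By hypothesis only finitely many $i$ contribute. So (4.2) equals $c_1|y|$ for small $y$, with $c_1$ constant.

For small $y$, the function $z\mapsto f''_w((1+zE_{d1})[y])$ on $F\backslash\mathbb A$ is constant, since it is invariant under $N\widehat A$ and a large ball at $\infty$. So $f''_w([y])$ is a Whittaker coefficient of the constant term along $Q_0$. It equals $|y|^{1-d}\omega(\bar w)\,a(\mathrm{ct}(f))$, where $\bar w$ is the image of $w$ in the Jacquet module.

Comparing the two expressions at $y$ and at $y/t$ gives $(q^d-1)c_1=0$. Hence $c_1=0$ and $\omega(\bar w)a(\mathrm{ct}(f))=0$. We can choose $w$ with $\omega(\bar w)=1$, because averaging over $[O_\infty^\times]$ does not change $\bar w$. ∎

## 4.3. Proof of Proposition 10

Part (1) follows from Lemma 12 and Theorem 5(2). The two kinds of eigensystem are separated by $\Theta$, by Lemma 6.

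For (2), consider the $f\in\mathcal M_{\mathfrak n}\otimes\kappa$ with $a(Tf)=0$ for all $T$. Lemmas 13 and 11 give $\mathrm{ct}(f)=0$. So $f$ is cuspidal, and $f=0$ by Lemma 11. By Nakayama's lemma, $a$ generates $\mathcal M_{\mathfrak n}^\vee$.

For (3), it suffices to show that the kernel of $\Theta$ on $\mathcal M_{\mathfrak n}\otimes R$ is $\mathcal S_{\mathfrak n}\otimes R$ for every finite $R$. By (1) and Lemma 6(3), for $i>e+1$ the operator $\sum_{\deg n=i}T_n$ acts on $\mathcal M_{\mathfrak n}$ as a unit times $\Theta$. If $\Theta f=0$, then Lemmas 13, 11 and 12 show that $f$ is cuspidal.

By Lemma 2, $f$ lifts to an element $\tilde f$ of $\mu(\mathcal A_0^d)$ with the same character. By Lemma 3, $\sum_nT_n\tilde f\,s^{\deg n}$ is a polynomial. So $\Theta$ kills the $\mathfrak n$-component of $\tilde f$, which is therefore a lift of $f$ to $\mathcal S_{\mathfrak n}$. ∎

# Chapter 5. Two correspondences and a Lefschetz theorem

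Let $\mathrm{Fr}$ denote pullback by the Frobenius endomorphism of a $k$-scheme. On geometric cohomology with coefficients $\mathcal O(d)$, we have $\mathrm{Fr}=q^d\sigma$. This chapter proves the following.

**Proposition 14.** *Let $\gamma\in\mathcal S_d$.*

1. *On $H^i(X_{d,\bar F})$, the operator $\Theta$ factors Galois equivariantly through $H^i(\Omega_{\bar F})$.*
2. *We have $\Theta\zeta(\gamma)=0$ in $H^d(\bar X_{d,S},\mathcal O(d))$.*
3. *There is $\alpha\in H^d(\bar X_{d,S},\mathcal O(d))$ with $\zeta(\gamma)=D(\mathrm{Fr})\alpha$ on $\bar Y_{d,S}$.*

In this chapter, homology is taken over $\bar k$ and we omit the bars.

## 5.1. A compactification

Let $\mathbf P\to\mathbb P$ be the bundle of lines in $\mathscr O(-1)\oplus\bigoplus_{i=0}^d\mathscr O(-q^i)$. Write its points as $(x,[g:g_0:\dots:g_d])$. Define $\widetilde X\subset\mathbf P$ by
$$\sum_{i=0}^dg_i\tau^ix=g\cdot tx .$$
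Let $X^\infty\subset\widetilde X$ be the locus $g=0$, and let $X^+$ be its complement. Then $X_d$ is the open part of $X^+$ where $x$ is injective. Over $S$ it is also closed in $X^+$.

At a point of $X^+\setminus X_d$, the kernel of $x$ is a nonzero ideal of $V$. So $X^+\setminus X_d$ is the union, over $v\mid N$, of closed subsets fixed pointwise by the units congruent to $1$ modulo $N/v$. Since $\theta$ is primitive, all $G$-stable open sets between $X_d$ and $X^+$ have the same $\theta$-part of Borel-Moore homology.

## 5.2. The correspondences

**5.2.1.** Let $\mathbb P^a$ be the projective space of nonzero $P=\sum_{i\le a}p_i\tau^i$. For $x'\in\Omega$, the image of $Px'$ has dimension at least $m-a$ over $k$. So we have a diagram
$$\Omega\longleftarrow\Omega\times\mathbb P^a\longrightarrow\mathbb P\setminus L_{m-a-1},\qquad(x',P)\mapsto Px'.\tag{5.1}$$

Take $a=e$. The part of $X^+$ where $x\notin L_d$ is a closed subscheme of $\mathbb P\setminus L_d$. Pushing forward to $\mathbb P\setminus L_d$, and then pulling back and pushing forward in (5.1), gives
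$$\rho:H_d^{\mathrm{BM}}(X_d)\to H_d^{\mathrm{BM}}(\mathbb P\setminus L_d)\to H^d(\Omega,\mathcal O(d)).$$

**Lemma 15.** *On $Y_{d,S}$ we have $\rho(\alpha)=D(\mathrm{Fr})\alpha$.*

*Proof.* Let $(\phi',x')\in Y_{d,S}$. The point $Px'$ lies in $X^+$ when $\phi Px'=P\phi'x'$ for some $\phi$ of degree at most $d$. The polynomial $\phi P-P\phi'$ has degree at most $d+e=m-1$, and $x',\dots,\tau^{m-1}x'$ is a basis. So this condition is, scheme-theoretically, the equation $\phi P=P\phi'$.

Over the generic point of $S$, a solution $P$ is the composite of a power $\tau^b$ and a separable isogeny of $\tau$-degree $i$, with $i+b\le e$.

We check that the solutions are reduced. A first-order deformation with $\phi'$ fixed satisfies $\dot\phi P=\dot P\phi'-g_0\dot P$. Consider the quotient of the twisted polynomial ring by the left ideal generated by $P$. Right multiplication by $\phi'$ acts on it. Its eigenvalues are $g_0'^{\,q^a}$ for $a<b$, together with elements of $\bar k$. None of them equals $g_0=g_0'^{\,q^b}$. Hence $\dot P=P_1P$ for some $P_1$, and $\dot\phi=P_1\phi-g_0P_1$. Since $\deg\dot\phi\le d=\deg\phi$, the polynomial $P_1$ is a scalar, so the deformation is trivial.

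Thus, after shrinking $S$, the inverse image of $X^+$ is finite étale over $Y_{d,S}$, and the intersection is transverse. Components on which $Px'$ is not injective contribute nothing to the $\theta$-part. The others give
$$\sum_{\deg n+b\le e}T_n\mathrm{Fr}^b=D(\mathrm{Fr}).\qquad∎$$

**5.2.2. Proof of Proposition 14(1) and (2).** Take $a=e+1$ and multiply (5.1) by $\mathbb A^1$. The map $(x,g_0)$ embeds the part of $X^+$ where $x\notin L_{d-1}$ as a closed subscheme of $(\mathbb P\setminus L_{d-1})\times\mathbb A^1$. As before we obtain
$$\rho':H^{\mathrm{BM}}_{2d-i}(X_d)\to H^i(\Omega\times\mathbb A^1,\mathcal O(d)).$$
There are compatible maps over $S$ and over $\bar F$.

Restrict along the graph of $g_0:X_{d,S}\to\mathbb A^1$. Now $\phi P-P\phi'$ has degree at most $m$ and has no constant term. It vanishes, because $\tau x',\dots,\tau^mx'$ is a basis.

After shrinking $S$, the resulting scheme classifies separable isogenies of $\tau$-degree at most $e+1$. It is proper over $X_{d,S}$ with finite fibers. It is a local complete intersection of the expected dimension, hence flat. It is generically étale by the computation in Lemma 15. So the restriction of $\rho'$ is $\Theta$, which proves (1).

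The class $\zeta(\gamma)$ is defined on all of $X_d$, so it gives an element of $H^{\mathrm{BM}}_d(X_d)$. Its image under $\rho'$ lies in $H^d(\Omega\times\mathbb A^1,\mathcal O(d))=H^d(\Omega_{\bar F},\mathcal O(d))$, and can be computed over $\bar F$. There $H^d(X_{d,\bar F})=0$, since $X_{d,\bar F}$ is affine of dimension $d-1$. This proves (2). ∎

## 5.3. Proof of Proposition 14(3)

By Lemma 15, it suffices to show that $\rho$ is surjective.

**5.3.1.** We first show that every $\sigma$-invariant class in the $\theta$-part of $H_d^{\mathrm{BM}}(\mathbb P\setminus L_d)$ comes from $X_d$.

The subscheme $\widetilde X$ is cut out by $m$ sections of the ample line bundle $\mathscr O_{\mathbf P}(1)$. Its complement is smooth of dimension $m+d$ and is covered by $m$ affine open sets. So the complement has $H_c^i=0$ for $i\le d$. Hence $H_{d-1}(\widetilde X)=H_{d-1}(\mathbf P)$, whose $\theta$-part is zero.

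Therefore, on $\theta$-parts, the top arrow in the following commutative square is surjective. The bottom arrow is bijective, because $G$ acts trivially on the homology of $\mathbb P$.
$$\begin{array}{ccc}H_d^{\mathrm{BM}}(X^+)&\longrightarrow&H_{d-1}(X^\infty)\\ \downarrow&&\downarrow\\ H_d^{\mathrm{BM}}(\mathbb P\setminus L_d)&\longrightarrow&H_{d-1}(L_d)\end{array}$$

The scheme $L_d$ is stratified by the complements $\Omega_W$ of the rational hyperplanes in $\mathbb P(W)$, for $\dim W\le d$. Over $\Omega_W$, the map $X^\infty\to L_d$ is a projective bundle with fibers of dimension $d-\dim W$. So the cone of $R\Gamma(L_d)\to R\Gamma(X^\infty)$ is built from the complexes $R\Gamma_c(\Omega_W)(-i)$ with $1\le i\le d-\dim W$.

On these complexes, the eigenvalues of $\sigma$ lie in $\{q,\dots,q^{d-1}\}$. None is congruent to $1$ modulo $\ell$. Hence the image of the right vertical arrow contains all $\sigma$-invariant classes, and the claim follows.

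**5.3.2.** It remains to show that $\sigma$-invariant classes of $H_d^{\mathrm{BM}}(\mathbb P\setminus L_d)$ map onto $H^d(\Omega,\mathcal O(d))$. We check this before taking $\theta$-parts.

Let $V'\subset V$ have dimension $e$, and put $W=(V/V')^*$. Then $\Omega_W$ is closed in $\mathbb P\setminus L_d$, and $\sigma$ acts trivially on $H_d^{\mathrm{BM}}(\Omega_W)=H^d(\Omega_W,\mathcal O(d))$. The inverse image of $\Omega_W$ in $\Omega\times\mathbb P^e$ is the section given by the polynomial $P$ with kernel $x'(V')$. So (5.1) acts on these classes as pullback along
$$\Omega\to\Omega_W,\qquad x'\mapsto\Big(\bar u\mapsto\prod_{u\in\bar u}x'(u)\Big).$$

On Orlik-Solomon algebras this is $e_{\bar u}\mapsto\sum_{u\in\bar u}e_u$. It commutes with $\partial$ up to the unit $q^e$. Since $\mathcal A_0^d=\partial\mathcal A^{d+1}$, it suffices to prove surjectivity in degree $d+1$. There the sum of these maps over all $V'$ is
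$$\bigoplus_{\dim V'=e}\mathrm{St}(V/V')\to\bigoplus_{\dim V''=d+1}\mathrm{St}(V''),$$
which transports a class to every complement $V''$ of $V'$.

Up to a power of $q$, this is the standard intertwining operator between the Harish-Chandra inductions to $\mathrm{GL}_k(V)$ from two opposite parabolic subgroups. That operator is an isomorphism over any ring in which $p$ is invertible [HL]. ∎

# Chapter 6. Proof of Theorem 9

We build an extension of Galois modules from relative cohomology, use it to define $\Upsilon$, and compare $\Upsilon$ with $\varpi$.

## 6.1. The extension

**6.1.1.** Over $\bar F$ we have an exact sequence
$$H^{d-2}(X_d)\to H^{d-2}(X_{d-1})\to H^{d-1}(X_d,X_{d-1})\to H^{d-1}(X_d)\to0 .$$
By Lemma 4, it is $\mathbb T$-equivariant, and so is the map $H^{d-2}(X_{d-1})\to B$.

That map kills the image of $H^{d-2}(X_d)$. Indeed, $\Theta$ is injective on $B$ by Lemma 6. Galois acts on $\Theta H^{d-2}(X_d)$ through a Tate twist, by Proposition 14(1). But each $V_\pi$ is irreducible and ramified.

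Pushing out and localizing at $\mathfrak n$ gives
$$0\to B\to\widetilde H\to H^{d-1}(X_{d,\bar F})_{\mathfrak n}\to0 .$$

**6.1.2.** Let $C$ be the image of $\widetilde H$ in the direct summand $\bigoplus_\Pi V_\Pi$ of $H^{d-1}(Y_{d,\bar F},K)$, where $\Pi$ runs over the eigensystems in $\mathcal S_{\mathfrak n}$. It is a full lattice, by Proposition 7 and irreducibility. Let $M$ be the image of $\widetilde H$ in
$$C\oplus(\widetilde H\otimes K)[\Theta^{-1}].$$
Then $B\subset M$. By Proposition 14(1), the second summand is an extension of a sum of copies of $K(1-d)$ by $B\otimes K$.

Let $\mathscr C$ be the category of Galois subquotients of finite sums of copies of $M$. By Chebotarev's theorem, its simple objects are among $\bar\rho$ and $\kappa(1-d)$. We have $\bar\rho^{\,0}\ne0$ and $\kappa(1-d)^0=0$.

At a finite place $v$, inertia acts on $M$ through a finite group of order prime to $\ell$. By Section 3.3, we need only check that the extension in the second summand splits over $I_v$. Its class lies in a sum of copies of the Frobenius invariants of $B^{I_v}(d-2)\otimes K$. These vanish by weights if $d>2$. If $d=2$, then $B^{I_v}=0$ for $v\mid N$, while for $v\nmid N$ the modular curve and its cusps have good reduction [Dr]. Consequently $j_*$ is exact on $\mathscr C$.

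**Lemma 16.** *The $\mathbb T$-module $M^0$ is cyclic, and $\Theta M^0=B^0=\ker(M^0\to C^0)$. The quotient $M/B$ is torsion free.*

*Proof.* By Proposition 7, $H_c^{d-1}(Y_d)^0$ maps onto $H^{d-1}(X_d)^0$, and $H_c^{d-2}(Y_{d-1})^0$ maps onto $B^0$. The map from $H_c^{d-2}(Y_{d-1})$ to $H^{d-1}(X_d,X_{d-1})$ factors through the connecting map to $H_c^{d-1}(Y_d)$. So $\mathcal M_{\mathfrak n}^\vee$ maps onto $M^0$, which is cyclic by Proposition 10(2).

By Proposition 10(3), we have surjections $\mathcal S_{\mathfrak n}^\vee\to M^0/\Theta M^0\to C^0$. The outer terms are free of the same rank, so $\ker(M^0\to C^0)=\Theta M^0$. This kernel contains $B^0$. Conversely, $\Theta M^0\subset B^0$ by Proposition 14(1).

The torsion of $M/B$ is a subquotient of $B\otimes K$, so all its constituents are $\bar\rho$. Its $0$-part vanishes, because $(M/B)^0=C^0$ is torsion free. Hence it is zero. ∎

## 6.2. Cohomology on the affine line

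For $Z\in\mathscr C$, let $\mathbf H(Z)$ be the direct summand of $H^1(\bar{\mathbb A}^1,j_*Z(d))$ on which $\sigma-1$ is topologically nilpotent.

The representation $\bar\rho$ is irreducible and ramified, so it has no geometric invariants. Hence the eigenvalues of $\sigma$ on $H^0(\bar{\mathbb A}^1,j_*Z(d))$ are congruent to $q^{-1}\not\equiv1$. It follows that $\mathbf H$ is exact, and so preserves torsion freeness. It also follows that
$$H^1(\operatorname{Spec}A,j_*Z(d))=\mathbf H(Z)^{\sigma=1},\qquad H^2(\operatorname{Spec}A,j_*Z(d))=\mathbf H(Z)/(\sigma-1).$$

Since $H^1(\bar{\mathbb A}^1,\kappa)=0$, we have $\mathbf H(\kappa(1-d))=0$. Therefore **a morphism in $\mathscr C$ that is bijective on $0$-parts is bijective on $\mathbf H$**. In particular $\mathbf H(M/B)=\mathbf H(C)$, and we have an exact sequence
$$0\to\mathbf H(B)\to\mathbf H(M)\to\mathbf H(C)\to0.\tag{6.1}$$

**Lemma 17.** *The operator $\Theta$ induces an isomorphism $\mathbf H(M)/I\mathbf H(M)\to\mathbf H(B)$. On $\mathbf H(M)$ we have*
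$$(\mathrm{Fr}-q^d)D(\mathrm{Fr})=-\Theta.\tag{6.2}$$

*Proof.* The map $\Theta:M^0/IM^0\to B^0$ is a surjection from a cyclic $\mathfrak h_{\mathfrak m}$-module onto a faithful one. So it is bijective. Put $B'=B+\Theta M$. Both maps in
$$M/IM\xrightarrow{\ \Theta\ }B'/IB'\longleftarrow B$$
are bijective on $0$-parts, which gives the first claim.

Identity (6.2) says $\Delta(\mathrm{Fr})=0$, and it may be checked after tensoring with $K$. The sequence (6.1) then splits into Hecke eigenspaces. On $\mathbf H(V_\Pi)$, the operator $\mathrm{Fr}$ is killed by $(s-q^d)\chi_\Pi(s)$. On $\mathbf H(V_\pi)$ it is killed by $\chi_\pi(s)$, because the additional eigenvalue $q^{d-1}$ is not congruent to $q^d$. Now apply Lemma 6. ∎

## 6.3. The map $\Upsilon$

By Proposition 10(1), the residue map on $\widetilde H$ factors through $M$. It kills $B$, and it induces a $\sigma$-invariant map $\mathrm{res}:\mathbf H(M)\to\mathcal M_{\mathfrak n}$. Since $\Theta\mathbf H(M)\subset\mathbf H(B)$, the image is killed by $\Theta$. So the image lies in $\mathcal S_{\mathfrak n}$.

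By Lemma 6(2), $\eta$ is a unit at $\mathfrak n$. We define $\Upsilon$ as the composite
$$\mathcal Y=\mathbf H(B)/(\sigma-1)\ \xleftarrow[\ \sim\ ]{\ \eta^{-1}\Theta\ }\ \mathbf H(M)/(I,\sigma-1)\ \xrightarrow{\ \pm\mathrm{res}\ }\ \mathcal S_{\mathfrak n}/I\mathcal S_{\mathfrak n}=\mathcal S_d/I\mathcal S_d,$$
where the sign is the universal one in (6.3) below. On $V_\pi$, the operator $\eta^{-1}\Theta$ is multiplication by $\xi_\pi$.

## 6.4. Proof

**6.4.1. The map $\varpi$ is a connecting homomorphism.** Let $\gamma\in\mathcal S_d$. The class $\zeta(\gamma)$ has an image $\bar\zeta(\gamma)$ in
$$H^1(S,(M/B)(d))=H^1(\bar S,(M/B)(d))^{\sigma=1}.$$
Its residue at a finite place $v$ lies in $(M/B)^{I_v}(d-1)$, which is torsion free by Lemma 16. The component of this residue in $C$ vanishes by weights. The other component vanishes by Proposition 14(2), because $\Theta$ is invertible there. Hence
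$$\bar\zeta(\gamma)\in\mathbf H(M/B)^{\sigma=1}=\mathbf H(C)^{\sigma=1}.$$

Over $S$, restriction to the boundary gives a morphism $Rg_{0*}\mathcal O\to B[2-d]$, where $g_0:X_{d,S}\to S$. It induces $\varpi$, and it vanishes on $R^{d-2}g_{0*}\mathcal O$ by 6.1.1. So it factors through the top cohomology sheaf, where it is the class of the extension $\widetilde H$ up to sign.

Therefore $\pm\varpi(\gamma)$ is the image of $\bar\zeta(\gamma)$ under the connecting map $\mathbf H(C)^{\sigma=1}\to\mathbf H(B)/(\sigma-1)$ of (6.1). In particular $\varpi(\gamma)\in\mathcal Y$.

**6.4.2. Invariant classes are determined by their residues.** Each space $\mathbf H(V_\Pi)^{\sigma=1}$ has dimension one. The residue is nonzero on it, by Proposition 8 and because $\chi_\Pi(q^d)\neq0$. So $\mathrm{res}$ is injective on the torsion free module $\mathbf H(C)^{\sigma=1}$.

By Proposition 8 again, $\bar\zeta(\gamma)$ depends only on the $\mathfrak n$-component of $\gamma$. The same then holds for $\varpi(\gamma)$.

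**6.4.3. The identity $\varpi\Upsilon=1$.** Let $\alpha\in\mathbf H(M)$, and put $\beta=q^d\eta^{-1}D(\mathrm{Fr})\alpha$. By (6.2),
$$(\sigma-1)\beta=-\eta^{-1}\Theta\alpha\in\mathbf H(B).$$
So the image of $\beta$ in $\mathbf H(C)$ is $\sigma$-invariant. Its residue is $q^d\eta^{-1}D(q^d)\,\mathrm{res}(\alpha)$. By Proposition 8 and 6.4.2, this image is $\pm\bar\zeta(\mathrm{res}\,\alpha)$. By 6.4.1,
$$\varpi(\mathrm{res}\,\alpha)=\pm\,\eta^{-1}\Theta\alpha\quad\text{in }\mathcal Y.\tag{6.3}$$

**6.4.4. The residue map is surjective.** Let $\gamma\in\mathcal S_{\mathfrak n}$. Take $\alpha$ as in Proposition 14(3), and let $\alpha_1$ be its image in $H^1(\bar S,C(d))$. After tensoring with $K$, we have $D(\mathrm{Fr})\alpha_1=\bar\zeta(\gamma)$. So $(\mathrm{Fr}-q^d)D(\mathrm{Fr})$ kills $\alpha_1$ rationally.

The residues of $\alpha_1$ at finite places lie in a torsion free module on which $\mathrm{Fr}$ has eigenvalues of absolute value $q^{(d+1)/2}$. The roots of $(s-q^d)\chi_\Pi(s)$ have absolute value $q^d$ or $q^{d/2}$. So these residues vanish, and $\alpha_1\in H^1(\bar{\mathbb A}^1,j_*C(d))$.

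Project $\alpha_1$ to $\mathbf H(C)$ and lift it to $\alpha_2\in\mathbf H(M)$. Taking residues at $\infty$ and using Proposition 8 gives
$$D(q^d)\,\mathrm{res}(\alpha_2)=\pm q^d\eta^{-1}D(q^d)\gamma .$$
The operator $D(q^d)$ is injective on $\mathcal S_{\mathfrak n}$. Hence $\gamma=\pm\,\mathrm{res}(q^{-d}\eta\alpha_2)$.

**6.4.5. Conclusion.** By 6.4.4, $I\mathcal S_{\mathfrak n}=\mathrm{res}(I\mathbf H(M))$. So (6.3) and 6.4.2 show that $\varpi$ kills $I\mathcal S_d$. Equation (6.3) then says $\varpi\circ\Upsilon=\mathrm{id}$, and 6.4.4 says that $\Upsilon$ is surjective. This proves (1) and (2).

The module $\mathbf H(B)$ is free, so $\mathcal Y$ has the same order as $\mathcal O/\det(\sigma-1\mid\mathbf H(B))$. This determinant is a unit times $\prod_{\pi\mid\mathfrak m}\xi_\pi$, which proves (3). ∎

## 6.5. The case $d=2$

Condition (2.1) now reads $\ell\nmid q(q+1)|V^\times|$. The scheme $Y_{1,F}$ is the spectrum of the maximal subfield of the $N$-th Carlitz cyclotomic field in which $\infty$ splits completely. The $x(u)$ are Carlitz torsion points, up to a common factor.

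Hence $B$ has rank one, $\mathfrak h=\mathcal O$, and $\mathcal Y=H^2(A[1/N],B(2))$. The map $\varpi$ sends $[u:v]$ to the cup product of the corresponding cyclotomic units. The number $\xi=\xi_\pi$ is the value $L(\theta^{-1},-1)$ of the complete $L$-function.

Let $\mathcal T$ be the $\mathfrak n$-part of $H^1$ of the complete Drinfeld modular curve over $\bar F$. Its cohomology relative to $Y_1$ is an extension of $\mathcal T$ by $B$. This extension is contained in $M$ and has the same $0$-part. The operator $\eta^{-1}\Theta$ maps it onto $B$ and is multiplication by $\xi$ on $B$. We obtain the exact sequence
$$0\to(\mathcal S_2/I\mathcal S_2)(-1)\to\mathcal T/I\mathcal T\to B/\xi B\to0,$$
which the residue map splits at $\infty$.

Up to a Tate twist, this is the sequence from which $\Upsilon$ is defined in [FKS, §3]. The map of Section 6.3 is its connecting homomorphism in cohomology with compact support at $\infty$. By Poitou-Tate duality, this is the map given by the Galois action on $\mathcal T/I\mathcal T$.

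That definition requires a sign and a generator of the cyclic quotient, and a different choice multiplies $\Upsilon$ by a unit. Our generator is the one given by pairing with the modular unit whose divisor is $\xi$ times the $\theta$-part of the cusp $\infty$. With this normalization, Theorem 9 says that $\varpi$ and $\Upsilon$ are mutually inverse, with no hypothesis on $\xi'$.
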